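\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{gabber}{Gabber's theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\varphi}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}

\title{Gaussian fields with hyperuniform zeroes are holomorphic}
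\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which Gaussian fields $\R^d\to\R^d$ have hyperuniform zeroes, among the smooth, centred, non-degenerate fields that are translation invariant up to deterministic matrix factors. Correlations may decay like an arbitrarily small power. The variance of the number of zeroes in a ball grows at least like the volume, unless $d$ is even and the field is holomorphic up to such a factor and a linear change of variable. In that case it grows like the surface area. In particular this class contains no hyperuniform example in $\R^3$, and the Gaussian entire function is its only isotropic example in any dimension.
\end{abstract}
\maketitle

\section{Introduction}

A stationary point process in $\R^d$ is \emph{hyperuniform} if the number of its points in the ball $B_R$ has variance $o(R^d)$. One of the basic examples is the zero set of the Gaussian entire function (GEF), the circular complex Gaussian field with covariance $e^{z\bar w}$; see \cite{FH,ST}. Apart from its holomorphic relatives, no Gaussian field with decaying correlations is known to share this property, and non-existence has been proved only for special classes. The state of the problem is described in \cite[Section 3.2.2]{LRsurvey}.

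In this paper we show, in every dimension and under mild hypotheses, that the holomorphic examples are the only ones. There are two steps. Hyperuniformity forces all of the zeroes to have the same orientation, and a common orientation forces the Cauchy--Riemann equations.

\subsection{Results}
By a \emph{field} we mean a centred Gaussian field $F:\R^d\to\R^d$ with $C^\infty$ sample paths. Its components may depend on each other in any way. Two fields $F$ and $G$ are \emph{equivalent} if $G$ has the law of $gF$ for a deterministic smooth map $g:\R^d\to GL_d(\R)$. We call $F$ \emph{homogeneous} if every translate $F(\cdot+a)$ is equivalent to $F$. The zeroes then form a stationary point process, and we write
\[
N(W)=\#\{x\in W: F(x)=0\}.
\]
Stationary fields are homogeneous. So is the GEF, which is not stationary. We call $F$ \emph{isotropic} if $F\circ O$ is equivalent to $F$ for every $O\in SO(d)$.

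A homogeneous field is \emph{non-degenerate} if, for all non-zero $x,v\in\R^d$,
\begin{equation}\label{eq: ND}
\text{each of the vectors }(F(0),F(x))\text{ and }(F(0),\partial_vF(0))\text{ has a density.}
\end{equation}
We measure dependence by
\[
\p(x)=\sup_{\eta,\eta'\ne0}\big|\operatorname{Corr}(\eta\cdot F(0),\eta'\cdot F(x))\big|.
\]
Finally, $F$ is of \emph{holomorphic type} if $d=2n$ and, after a linear change of variable, $F$ is equivalent to a field whose sample paths are holomorphic maps $\C^n\to\C^n$.

\begin{thm}\label{thm: main}
Let $F$ be homogeneous and non-degenerate, and suppose that
\begin{equation}\label{eq: decay}
\p(x)=O(|x|^{-\alpha})\quad\text{for some }\alpha>0.
\end{equation}
\begin{enumerate}[label={\rm(\alph*)}]
\item If $F$ is of holomorphic type, then $\var[N(B_R)]\sim cR^{d-1}$ as $R\to\infty$, for some $c>0$.
\item Otherwise $\liminf_{R\to\infty}R^{-d}\var[N(B_R)]>0$.
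\end{enumerate}
\end{thm}

\begin{cor}\label{cor: main}
Suppose that $F$ satisfies the hypotheses of Theorem~\ref{thm: main} and has hyperuniform zeroes. Then $d$ is even. If $d=2$, then $F$ is equivalent to the GEF after a linear change of variable. If $F$ is isotropic, then $d=2$ and the change of variable may be taken to be a dilation.
\end{cor}

Let $\rho^+$ and $\rho^-$ be the intensities of the zeroes at which $\det dF$ is positive and negative, and let $\rho=\rho^++\rho^-$. Theorem~\ref{thm: main} follows at once from the next two results.

\begin{prop}\label{prop: LB}
Let $F$ be homogeneous and non-degenerate and satisfy \eqref{eq: decay}. If $\rho^+\rho^->0$, then
\[
\liminf_{R\to\infty}R^{-d}\var[N(B_R)]>0.
\]
\end{prop}

\begin{thm}\label{thm: rigid}
A homogeneous non-degenerate field satisfies $\rho^+\rho^-=0$ if and only if it is of holomorphic type. In this case $\p$ decays faster than any power, and $\var[N(B_R)]\sim cR^{d-1}$ with $c>0$.
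\end{thm}

Note that Theorem~\ref{thm: rigid} has no mixing hypothesis.

\subsection{Discussion}
Although hyperuniformity concerns second moments, these results reduce it to a computation of first moments. In Section~\ref{sec: form} we attach to a homogeneous field on $\R^{2n}$ constant $2$-forms $\pm\beta_1,\dots,\pm\beta_n$, which measure how far the translations are from commuting. Lemma~\ref{lem: Pf} gives
\[
\rho\ge(2\pi)^{-n}|\beta_1\wedge\dots\wedge\beta_n|.
\]
Under the hypotheses of Theorem~\ref{thm: main}, the zeroes are hyperuniform exactly when equality holds.

In the plane, the link between orientation and complex structure is elementary: a two-dimensional space of real $2\times2$ matrices on which the determinant is definite is a copy of $\C$. Nothing so simple is true in higher dimensions. For even $d\ge4$, the matrices $t+S$, with $t$ scalar and $S$ skew-symmetric, form a linear space on which $\det\ge0$. No pair of complex structures makes them all complex linear. To rule out such spaces we have to use the derivatives of $F$ of all orders.

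Some hypothesis is needed, since a randomly shifted lattice is the zero set of a stationary Gaussian field (Section~\ref{sec: lattice}). We do not know whether \eqref{eq: decay} can be dropped while \eqref{eq: ND} is kept. We do not treat non-centred fields, or zero sets of positive dimension.

\subsection{Background and motivation}
The perimeter law for the GEF goes back to Forrester and Honner \cite{FH}. Shiffman and Zelditch \cite{SZ} proved its analogue for the common zeroes of independent holomorphic sections on K\"ahler manifolds. By Sodin's rigidity theorem \cite{So}, the GEF is essentially the only Gaussian \emph{analytic} function on $\C$ with stationary zeroes.

For stationary processes on the line, Lachi\`eze-Rey \cite{LR} and Assaf, Buckley and Feldheim \cite{ABF} proved that the variance is at least linear unless the process is a random cosine. Both arguments project onto the second Wiener chaos, a method that originates with Slud \cite{Sl}. For stationary fields in higher dimensions, the most general results we know of are due to Gass \cite{Ga}. He gives a spectral criterion for a chaos to have variance of at least volume order, and verifies it for nodal sets under structural assumptions, such as independence properties of the components or $F$ being a gradient. The obstacle he points out is that the chaos coefficients of a general vector field cannot be computed.

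Haimi, Koliander and Romero \cite{HKR} introduced a class of homogeneous planar fields that need be neither stationary nor analytic. It contains the short-time Fourier transforms of white noise. They showed that among these transforms the intensity is minimal exactly for generalised Gaussian windows, which is a planar instance of the equivalence in Theorem~\ref{thm: rigid}. Together with Feldheim \cite{FHKR}, they proved a perimeter law for the \emph{signed} count, and disproved hyperuniformity of the unsigned count for the first five Laguerre kernels by an explicit chaos computation. The screening of signed zeroes was known in physics \cite{Wi}. Our upper bound uses the same mechanism as these works: the signed count is a boundary integral.

\subsection{Outline of our methods}
As in \cite{Sl,LR,ABF}, we bound the variance from below by keeping only part of the chaos expansion. We keep the chaoses of order at least $p$, with $p$ so large that their correlations are integrable, and we never compute a coefficient. If both orientations occur, then the field can have a \emph{fold}, where a pair of zeroes is created. We test $N$ against a random variable that oscillates at frequency $t$ across the fold. The jump of $N$ contributes a term of order $1/t$, and the rest of space contributes $o(1/t)$. Nearly degenerate zeroes were used for a different variance lower bound by Nazarov and Sodin \cite{NS}.

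If only one orientation occurs, we study the linear space of possible Jacobian matrices at a zero. The matrices of rank one in its complexification determine a candidate for a complex structure on the source. Gabber's theorem on characteristic varieties shows that the candidate is defined in all directions. A Chern class argument then produces a complex structure on the target.

\section{Examples}
The examples below use a few facts from Sections~\ref{sec: form} and~\ref{sec: UB}, and are not needed in the proofs.

\subsection{Holomorphic fields}
Let $G_0,\dots,G_n$ be independent circular Gaussian entire functions on $\C^n$ with covariance $e^{z\cdot\bar w}$. The field $(G_1,\dots,G_n)$ is homogeneous and non-degenerate. So is the field with components $(G_j+G_0)(z+a_j)$, for any $a_1,\dots,a_n\in\C^n$. By Theorem~\ref{thm: rigid} both obey the surface law, although the second has dependent components.

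\subsection{Stationary fields and critical points}
For a stationary field all of the forms $\beta_j$ vanish, so $\rho^+=\rho^-$. Hence every non-degenerate stationary field satisfying \eqref{eq: decay} has variance at least $cR^d$ for large $R$.

In particular let $F=\nabla f$, where $f$ is a non-zero smooth stationary scalar Gaussian field whose covariance decays like some power. Then \eqref{eq: decay} follows by interpolation. The spectral measure of $f$ charges no affine hyperplane, whereas a failure of \eqref{eq: ND} would confine it to countably many of them. So the critical points of $f$ are never hyperuniform. In \cite{Ga} the corresponding lower bound assumes square integrability or isotropy.

\subsection{Short-time Fourier transforms}
Let $g_1,\dots,g_n$ be non-zero Schwartz functions on $\R^n$. Let $F:\R^{2n}\to\C^n$ consist of the short-time Fourier transforms of $n$ independent complex white noises with these windows. This field is homogeneous and $\p$ decays rapidly. It is non-degenerate, because non-trivial time-frequency shifts and their generators have no eigenvectors in $L^2$.

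If its zeroes are hyperuniform, then Proposition~\ref{prop: CR} and \eqref{eq: positive} show that the windows are common eigenfunctions of one $n$-dimensional space of operators $a\cdot\nabla+b\cdot t$. Solving these equations gives
\[
g_j(t)=\exp(-t\cdot Qt+b_j\cdot t+c_j),
\]
with the \emph{same} complex matrix $Q$ for all $j$. Conversely, such windows give a field of holomorphic type, by completing the square. For $n\ge2$, Gaussian windows of different widths therefore do not give hyperuniform zeroes.

\subsection{A degenerate field}\label{sec: lattice}
Let $F_j(x)=a_j\cos x_j+b_j\sin x_j$, with independent standard Gaussian coefficients. The zero set is a random translate of $\pi\Z^d$, which is hyperuniform for every $d$. Both \eqref{eq: ND} and \eqref{eq: decay} fail.

\section{A normal form for the field}\label{sec: form}

From now on $F$ is homogeneous and non-degenerate. Let $H$ be the real Gaussian Hilbert space that it generates, and let $E_x\subset H$ be the span of the components of $F(x)$. Write $E=E_0$, and let $P$ be the orthogonal projection onto $E$. Linear maps are extended to complexifications without comment. The product $\xi\cdot v=\xi^Tv$ is always bilinear.

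\subsection{Translations}
\begin{lem}\label{lem: form}
After multiplication by a deterministic smooth invertible matrix, $F_i(x)=U_xe_i$. Here $e_1,\dots,e_d$ is an orthonormal basis of $E$, and $U_x=\exp D_x$ is an orthogonal operator with $U_xE_y=E_{x+y}$. The skew-symmetric operators $D_v$ depend linearly on $v$ and have a common invariant domain containing $E$. The commutators $\Omega(v,w)=[D_v,D_w]$ preserve $E$ and commute with every $D_u$ and $U_u$, and
\begin{equation}\label{eq: Weyl}
U_xU_y=U_{x+y}\exp\big(\tfrac12\Omega(x,y)\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal G$ be the group of pairs $(a,U)\in\R^d\times O(H)$ such that $UE_x=E_{x+a}$ for all $x$. By homogeneity it projects onto $\R^d$. The pairs consisting of a point $x$ and an orthonormal basis of $E_x$ form a finite-dimensional submanifold of $\R^d\times H^d$ with two components. The group $\mathcal G$ acts faithfully on it by isometries. It is closed in the isometry group, since a limit of its elements preserves the inner products between all vectors of $\bigcup_xE_x$. By the Myers--Steenrod theorem \cite{MS}, $\mathcal G$ is a Lie group acting smoothly. In particular the elements of $E$ are smooth vectors.

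The kernel $\mathcal K$ of $\mathcal G\to\R^d$ preserves the compact fibre over $0$, so it is compact. Choose an $\operatorname{Ad}\mathcal K$-invariant complement $\mathfrak m$ of its Lie algebra $\mathfrak k$. As $\mathfrak k$ is an ideal, $[\mathfrak k,\mathfrak m]\subset\mathfrak k\cap\mathfrak m=0$. As $\R^d$ is abelian, $[\mathfrak m,\mathfrak m]\subset\mathfrak k$. Let $D_v\in\mathfrak m$ be the lift of $v$. Then \eqref{eq: Weyl} is the Baker--Campbell--Hausdorff formula, and $(U_xe_i)_i$ is a smoothly varying basis of $E_x$.
\end{proof}

We work in this normal form, and identify $E$ with $\R^d$ by means of the basis $(e_i)$. The operators $\Omega(v,w)$ commute and are skew-symmetric. Hence $E_\C=\bigoplus_\beta E^\beta$, where $\Omega=i\beta$ on $E^\beta\neq0$ and $\beta$ is a real $2$-form on $\R^d$. We call these forms the \emph{weights}. Note that $\overline{E^\beta}=E^{-\beta}$.

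Define a random matrix $A(x)$ by $(A(x)v)_i=U_x(1-P)D_ve_i$. By \eqref{eq: Weyl},
\begin{equation}\label{eq: deriv}
\partial_v(U_xe)=U_x\big(D_v-\tfrac12\Omega(x,v)\big)e,\qquad e\in E.
\end{equation}
So $dF(x)-A(x)$ is a linear function of $F(x)$, of norm $O(1+|x|)$. The matrix $A(x)$ is independent of $F(x)$ and its law does not depend on $x$. Let $V$ be the support of this law, a linear space of real $d\times d$ matrices. For a suitable inner product, the \emph{jet} $j_x=(F(x),A(x))$ is a standard Gaussian vector in $\R^d\times V$. We write $\cJ_x\subset H$ for the span of its components, so that $U_a\cJ_x=\cJ_{x+a}$.

The elements of $V$ are the matrices $v\mapsto(\langle h,D_ve_i\rangle)_i$ with $h\perp E$. Replacing $h$ by $e^{t\Omega(a,b)}h$ and differentiating, we see that
\begin{equation}\label{eq: inv}
\Omega(a,b)V\subset V\quad\text{for all }a,b\in\R^d.
\end{equation}

\subsection{The space of Jacobian matrices}
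The second half of \eqref{eq: ND} says that $Vv=\R^d$ for every real $v\ne0$. A space of matrices with this property is called \emph{transitive}. Equivalently, $\eta^TVv\ne0$ for all non-zero real $\eta$ and $v$, so the transposed space is transitive too. We shall repeatedly use the following consequence. If $M\in V$ annihilates $v\neq0$, then every vector near $v$ is annihilated by an element of $V$ near $M$. The same holds for left null vectors.

\begin{lem}\label{lem: trans}
A transitive space $V$ contains an invertible matrix. The determinant takes both signs on $V$ if and only if $V$ contains a matrix of corank one.
\end{lem}

\begin{proof}
If $Mv=0$ with $v\neq0$, choose $C\in V$ such that $Cv$ is not in the image of $M$. Then $M+tC$ has larger rank than $M$ for small $t\ne0$. This proves the first statement.

If $M$ has corank one, with right and left null vectors $v$ and $\eta$, then the derivative of $\det$ at $M$ is a non-zero multiple of $C\mapsto\eta^TCv$. So $\det$ changes sign. Conversely, the set $\{(M,[v])\in V\times\R\mathbb P^{d-1}:Mv=0\}$ has dimension $\dim V-1$. If no matrix has corank one, the non-empty fibres of its projection to $V$ have positive dimension. The singular matrices then have codimension at least two, and their complement is connected.
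\end{proof}

We use the Kac--Rice formulas in the form of \cite[Theorems 6.2--6.4 and Proposition 6.5]{AW}. Almost surely all zeroes are regular, and for a bounded or non-negative Borel functional $Z$ of the field,
\begin{equation}\label{eq: KR}
\E[N(W)Z]=(2\pi)^{-d/2}\int_W\E\big[\,|\det A(x)|\,Z\,\big|\,F(x)=0\big]\,dx.
\end{equation}
Likewise $\rho^\pm=(2\pi)^{-d/2}\E[(\det A(0))^\pm]$. Hence $\rho>0$, and \emph{$\rho^+\rho^->0$ exactly when $\det$ takes both signs on $V$.} The two-point intensity is
\[
\rho_2(x)=p_{F(0),F(x)}(0,0)\,\E\big[\,|\det A(0)\det A(x)|\,\big|\,F(0)=F(x)=0\big].
\]
It is continuous for $x\ne0$. For small $x$, the vector $(F(0),(F(x)-F(0))/|x|)$ is uniformly non-degenerate, so the density is $O(|x|^{-d})$. Under the conditioning $|\det A(0)|\le C|x|\,\|F\|^d_{C^2(B_1)}$, and conditioning does not increase the moments of this norm. Thus $\rho_2(x)=O(|x|^{1-d})$ near $0$, and $N(W)$ has finite variance for bounded $W$.

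The next lemma is a homogeneous form of Nicolaescu's stochastic Gauss--Bonnet--Chern formula \cite{Ni}.

\begin{lem}\label{lem: Pf}
If $d$ is odd, then $\rho^+=\rho^-$. If $d=2n$ and the weights, with multiplicity, are $\pm\beta_1,\dots,\pm\beta_n$, then $|\rho^+-\rho^-|=(2\pi)^{-n}|\beta_1\wedge\dots\wedge\beta_n|$.
\end{lem}

\begin{proof}
For odd $d$ the determinant is an odd function. Let $d=2n$, and regard the rows of $A(0)$ as $1$-forms $a_i$. Wick's formula gives $\E[a_1\wedge\dots\wedge a_d]=\Pf(\E[a_i\wedge a_j])$. Put $\Gamma_v=PD_v|_E$ and $\mathcal R_s(v,w)=-\Omega(v,w)+s[\Gamma_v,\Gamma_w]$. Since
\[
\E[a_i(v)a_j(w)]=\langle e_i,(-D_vD_w+\Gamma_v\Gamma_w)e_j\rangle,
\]
the matrix $(\E[a_i\wedge a_j])$ is $\mathcal R_1$.

We now use the usual transgression argument. With the graded bracket, $[\Gamma,\mathcal R_s]=0$, by the Jacobi identity and because $\Gamma$ commutes with $\Omega$. The polarised Pfaffian is invariant under $\mathfrak{so}(d)$, so
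\[
\Pf([\Gamma,\Gamma],\mathcal R_s,\dots,\mathcal R_s)=(n-1)\Pf(\Gamma,[\Gamma,\mathcal R_s],\mathcal R_s,\dots,\mathcal R_s)=0.
\]
Hence $\Pf(\mathcal R_s)$ does not depend on $s$. Finally $\Pf(\mathcal R_0)=\pm\beta_1\wedge\dots\wedge\beta_n$.
\end{proof}

\subsection{Characteristic covectors}
Let $\cM_k\subset H_\C$ be spanned by the vectors $D_{v_1}\cdots D_{v_l}e$ with $l\le k$ and $e\in E$, and put $\cM=\bigcup_k\cM_k$. Then $\cM_1=(\cJ_0)_\C$. These spaces split according to the weights, $\cM_k=\bigoplus_\beta\cM_k^\beta$.

The operators $D_v$ commute on $\gr\cM^\beta=\bigoplus_k\cM^\beta_k/\cM^\beta_{k-1}$. We regard this space as a module over the polynomials in $\xi\in\C^d$, with $\xi\cdot v$ acting as $D_v$. It is generated by $E^\beta$. Let $\Char^\beta\subset\C^d$ be its support. A finitely generated module supported at the origin is finite-dimensional, so
\begin{equation}\label{eq: char}
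\dim\cM^\beta=\infty\quad\Longrightarrow\quad\Char^\beta\text{ contains a non-zero point.}
\end{equation}

\begin{lem}\label{lem: char}
If $0\ne\xi\in\Char^\beta$, then there is a non-zero $\zeta\in\C^d$ such that $\zeta\xi^T\in V_\C$, and such that $\eta\cdot\partial_v^2F(0)\notin\cJ_0$ whenever $(\eta\cdot\zeta)(\xi\cdot v)\ne0$.
\end{lem}

\begin{proof}
By Nakayama's lemma there is a non-zero linear functional $\lambda$ on $\gr\cM$ with $\lambda(D_vm)=(\xi\cdot v)\lambda(m)$. Put $\zeta_i=\lambda(e_i)$. Then $\zeta\ne0$, as $E$ generates the module.

If a real matrix $C$ is orthogonal to $V$, then $\sum C_{ij}\partial_jF_i(0)\in E$. Applying $\lambda$ in degree one gives $\sum C_{ij}\zeta_i\xi_j=0$. This proves that $\zeta\xi^T\in V_\C$. In degree two, $\lambda$ takes the value $(\eta\cdot\zeta)(\xi\cdot v)^2$ on the class of $\eta\cdot\partial_v^2F(0)=D_v^2\sum\eta_ie_i$.
\end{proof}

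\section{Lower bound}

Here we prove Proposition~\ref{prop: LB}, so we assume \eqref{eq: decay} and that $\det$ takes both signs on $V$. Fix an integer $p>2d/\alpha$ and put $\omega(a)=(1+|a|)^{-\alpha/2}$, so that $\omega^p$ is integrable. Let $\Pi$ be the projection onto the Wiener chaoses of order at least $p$.

We regard $F$ as a random element of a Sobolev space $\cX=W^{s,2}(B_1;\R^d)$, with $s$ so large that $\cX\subset C^{2p+6}(\overline{B_1})$. For $h\in H$ write $\hat h(x)=\E[hF(x)]$. The map $h\mapsto\hat h\in\cX$ is Hilbert--Schmidt, and every $\hat h$ lies in the support of the law of $F$.

The kernel $r_{a,b}(x,y)=\E[U_aF(x)\otimes U_bF(y)]$ is $O(\omega(a-b)^2)$ on $B_2\times B_2$. By Cauchy--Schwarz, each of its derivatives is bounded there uniformly in $a$ and $b$. The interpolation inequality $\|r\|_{C^k}^2\le C_k\|r\|_{C^0}\|r\|_{C^{2k}}$ yields
\begin{equation}\label{eq: kernel}
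\|r_{a,b}\|_{C^k(B_2\times B_2)}\le C_k\,\omega(a-b)\quad\text{for every }k.
\end{equation}

\begin{prop}\label{prop: test}
There exist a function $Z\in C^p(\cX;\C)$, bounded together with its first $p$ derivatives, and a function $m\in L^1(\R^d)$ with $\int m\ne0$, such that
\[
\E[N(W)\,\Pi Z(F)]=\int_Wm(x)\,dx
\]
for every bounded Borel set $W$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop: LB}, assuming Proposition~\ref{prop: test}]
The field $U_aF$ has the law of $F$ and generates the same space $H$. Its zero set is that of $F$, translated by $-a$. Put $Z_R=\int_{B_R}Z(U_aF)\,da$. By dominated convergence,
\begin{equation}\label{eq: num}
\E[N(B_R)\,\Pi Z_R]=\int m(x)\,|B_R\cap(B_R-x)|\,dx\sim|B_R|\int m.
\end{equation}

Let $\mathbf D$ be the Malliavin derivative. A variable $X$ in the $q$'th chaos satisfies $\E\|\mathbf D^pX\|^2=q(q-1)\cdots(q-p+1)\E|X|^2$, so $\E|\Pi Z_R|^2\le\E\|\mathbf D^pZ_R\|^2$. The inner product of $\mathbf D^p[Z(U_aF)]$ and $\mathbf D^p[Z(U_bF)]$ is obtained by contracting two bounded $p$-linear forms on $\cX$ with $p$ copies of $r_{a,b}$. Multiply $r_{a,b}$ by a cut-off and expand it in a Fourier series. By \eqref{eq: kernel}, this gives $r_{a,b}=\sum f_l\otimes g_l$ on $B_1\times B_1$ with $\sum\|f_l\|_\cX\|g_l\|_\cX\le C\omega(a-b)$. Therefore
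\begin{equation}\label{eq: den}
\E|\Pi Z_R|^2\le C\int_{B_R}\int_{B_R}\omega(a-b)^p\,da\,db\le CR^d.
\end{equation}
Since $\Pi Z_R$ has mean zero, the result follows from \eqref{eq: num}, \eqref{eq: den} and Cauchy--Schwarz.
\end{proof}

\subsection{Existence of a fold}
\begin{lem}\label{lem: fold}
There is an $h\in H$ such that $f_0=\hat h$ has the following properties: $f_0(0)=0$, the matrix $df_0(0)$ has corank one, and $\eta\cdot\partial_v^2f_0(0)=1$ for unit right and left null vectors $v$ and $\eta$ of this matrix.
\end{lem}

\begin{proof}
If $\cM$ were finite-dimensional, it would be invariant under the groups $(U_{tv})_t$. Then $\langle U_{tv}e_1,e_1\rangle$ would be almost periodic in $t$, contrary to \eqref{eq: decay}. So \eqref{eq: char} and Lemma~\ref{lem: char} provide a pair $(\zeta,\xi)$.

By Lemma~\ref{lem: trans} there is an $M\in V$ of corank one, with null vectors $v$ and $\eta$. Singular matrices near $M$ also have corank one. By transitivity we may perturb $M$ first so that $\xi\cdot v\ne0$, and then so that also $\eta\cdot\zeta\ne0$. Thus $\eta\cdot\partial_v^2F(0)\notin\cJ_0$. Choose $h_1\in\cJ_0$ with $\hat h_1(0)=0$ and $d\hat h_1(0)=M$. Now add to it a suitable multiple of the component of $\eta\cdot\partial_v^2F(0)$ orthogonal to $\cJ_0$.
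\end{proof}

\subsection{Proof of Proposition~\ref{prop: test}}
We first describe the zeroes of functions near $f_0$. Write $x=x_1v+x'$ with $x'\perp v$, and $f=f_1\eta+f'$ with $f'\perp\eta$. Let $Q=\{|x_1|\le\ep,\ |x'|\le\ep\}$ with $\ep$ small. By the implicit function theorem, for $f$ in a neighbourhood of $f_0$ in $\cX$, the zeroes of $f'$ in $Q$ form a graph over $[-\ep,\ep]$. Let $u_f(x_1)$ be the value of $f_1$ on this graph.

For $f=f_0$ we have $u_f(0)=u_f'(0)=0$ and $u_f''(0)=1$. Decreasing $\ep$ and then the neighbourhood, we may assume that $u_f''>0$, that $u_f(\pm\ep)>0$, and that $u_f$ has an interior minimum. Put $\theta(f)=\min u_f$. Then $\theta$ is of class $C^{2p+3}$, and
\begin{equation}\label{eq: jump}
f\text{ has two zeroes in }Q\text{ if }\theta(f)<0,\text{ and none if }\theta(f)>0.
\end{equation}
Moreover $\theta(f_0)=0$ and $d\theta(f_0)f=\eta\cdot f(0)$. In terms of the unit vector $h_*=\eta\cdot F(0)$, this reads $d\theta(f_0)\hat k=\langle k,h_*\rangle$.

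By \eqref{eq: ND}, \eqref{eq: kernel} and compactness, there are $R_0>1$ and $c_0\in(0,1)$ such that
\[
\dist(h_*,E_x)\ge c_0\quad(x\notin Q),\qquad\dist(h_*,\cJ_x)\ge c_0\quad(|x|\ge R_0).
\]
Call a unit vector $k\in H$ \emph{good} if $\langle k,h_*\rangle\ge c_0$. Then $h_*$ is good. There is a good vector orthogonal to $E_x$ when $x\notin Q$, and one orthogonal to $\cJ_x$ when $|x|\ge R_0$. Fix a ball $\cU\subset\cX$ centred at $f_0$ on which $\theta$ has bounded $C^{2p+3}$ norm, and on which $d\theta(f)\hat k\ge c_0/2$ for every good $k$. Let $\Psi\ge0$ be a smooth function of $\|f-f_0\|_\cX^2$, with $\Psi(f_0)>0$, supported in a smaller concentric ball. We shall take
\[
Z=\Psi e^{it\theta}
\]
for a large $t$. Constants below do not depend on $t$ or $x$.

All of the estimates come from one change of variable. Let $\gamma$ be the standard Gaussian density, let $k$ be good, and let $\Phi$ vanish outside the support of $\Psi$. For any $f\in\cX$, the line $f+s\hat k$ meets $\cU$ in a (possibly empty) interval, on which we may substitute $\tau=\theta(f+s\hat k)$. This gives
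\begin{equation}\label{eq: line}
\int_\R(\Phi e^{it\theta})(f+s\hat k)\,\gamma(s)\,ds=\int_\R b_f(\tau)e^{it\tau}\,d\tau,\qquad b_f=\frac{\Phi\,\gamma}{\partial_s\theta}.
\end{equation}
Extended by zero, $b_f$ is supported in a fixed bounded interval, and $\|b_f\|_{C^l}\le C\|\Phi\|_{C^l}$ for $l\le2p+2$. So \eqref{eq: line} is $O(t^{-l}\|\Phi\|_{C^l})$, uniformly in $f$ and $k$. Since $F-k\hat k$ is independent of the standard Gaussian variable $k$, the same bound holds for $\E[(\Phi e^{it\theta})(F)]$. It also holds after conditioning on the values of any elements of $H$ orthogonal to $k$.

We next identify $m$. Let $\psi_x(\mathbf j)=\E[Z(F)\mid j_x=\mathbf j]$, defined by Gaussian regression, and put
\[
\Lambda\psi=(2\pi)^{-d/2}\E\big[\,|\det A(0)|\,\psi(0,A(0))\big].
\]
By \eqref{eq: KR}, $\E[N(W)Z]=\int_W\Lambda\psi_x\,dx$. Let $q$ be the polynomial of degree less than $p$ such that $\Lambda\psi=\E[q(j_0)\psi(j_0)]$ for all polynomials $\psi$ of degree less than $p$. If $X$ is a polynomial of degree less than $p$ in values of $F$, then \eqref{eq: KR} gives $\E[N(W)X]=\int_W\E[q(j_x)X]\,dx$. By $L^2$-continuity this holds for $X=Z-\Pi Z$. The required identity therefore holds with
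\[
m(x)=\Lambda\psi_x-\E[q(j_x)Z].
\]
This function is bounded. It remains to estimate its integral as $t\to\infty$.

\smallskip\noindent\emph{Distant points.} Let $|x|\ge R_0$. The functional $\psi\mapsto\Lambda\psi-\E[q(j_0)\psi(j_0)]$ is a signed measure with finite moments, and it annihilates polynomials of degree less than $p$. By Taylor's theorem, $|m(x)|\le C\sup|\nabla^p\psi_x|$.

Write $F=F^x+\Sigma_xj_x$ with $F^x$ independent of $j_x$, so that $\psi_x(\mathbf j)=\E[Z(F^x+\Sigma_x\mathbf j)]$. By \eqref{eq: kernel}, the operator $\Sigma_x:\R^d\times V\to\cX$ has norm $O(\omega(x))$. Each $p$'th derivative of $\psi_x$ is thus a sum of terms $t^l\,\E[(\Phi e^{it\theta})(F^x+\Sigma_x\mathbf j)]$, with $l\le p$ and $\|\Phi\|_{C^{p+2}}\le C\omega(x)^p$. Applying \eqref{eq: line} with a good $k\perp\cJ_x$, we get $|m(x)|\le Ct^{-2}\omega(x)^p$. Hence $m\in L^1$, and this region contributes $O(t^{-2})$.

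\smallskip\noindent\emph{The low chaoses.} For $|x|<R_0$, apply \eqref{eq: line} with $k=h_*$ and the extra factor $q(j_x)$. Along each line this factor is a polynomial in $s$, whose coefficients have expectations bounded uniformly in absolute value. So $\E[q(j_x)Z]=O(t^{-2})$.

\smallskip\noindent\emph{Intermediate points.} For $x\in B_{R_0}\setminus Q$, condition on $F(x)=0$ and apply \eqref{eq: line} with a good $k\perp E_x$ and the extra factor $|\det A(x)|$. Along each line this factor is the modulus of a polynomial in $s$. So $b_f$ is Lipschitz, with a constant of uniformly bounded expectation. One integration by parts, the Riemann--Lebesgue lemma and dominated convergence give
\[
\int_{B_{R_0}\setminus Q}\Lambda\psi_x\,dx=o(1/t).
\]

\smallskip\noindent\emph{The fold.} Take $k=h_*$ and $\Phi=\Psi$ in \eqref{eq: line}, and let $b$ be the average of $b_f$ over $f=F-h_*\hat h_*$. Then $b\in C^2$ has compact support, and by \eqref{eq: jump}
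\[
\int_Q\Lambda\psi_x\,dx=\E[N(Q)Z]=2\int_{-\infty}^0b(\tau)e^{it\tau}\,d\tau=\frac{2b(0)}{it}+O(t^{-2}).
\]
As $f_0$ is in the support of $F$ and $f_0(0)=0$, the function $f$ lies in any given neighbourhood of $f_0$ with positive probability. The line through such an $f$ crosses $\{\theta=0\}$ at a point where $\Psi>0$. Hence $b(0)>0$.

\smallskip
Adding the four contributions gives $\int m=2b(0)/(it)+o(1/t)$, which is non-zero for large $t$.\qed

\section{Upper bound}\label{sec: UB}

We now prove Theorem~\ref{thm: rigid} and Corollary~\ref{cor: main}. We no longer assume \eqref{eq: decay}. The main ingredient is the following algebraic statement, which is proved in Section~\ref{sec: algebra}.

\begin{prop}\label{prop: CR}
Suppose that $\det$ does not change sign on $V$. Then there are decompositions $\C^d=L\oplus\bar L$ and $E_\C=Y\oplus\bar Y$, with $Y$ invariant under $\Omega$, such that
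\[
D_\ell Y\subset Y\quad\text{for all }\ell\in L.
\]
Moreover $V_\C$ contains matrices $\zeta\xi^T$ of rank one, and for each of them $\xi$ annihilates $L$ or $\bar L$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm: rigid}}
A holomorphic map has non-negative Jacobian. Equivalence and linear changes of variable multiply the Jacobian at the zeroes by a function of constant sign. So a field of holomorphic type has $\rho^+\rho^-=0$.

Conversely, suppose that $\rho^+\rho^-=0$, and let $L$ and $Y$ be given by Proposition~\ref{prop: CR}. For $\ell,\ell'\in L$, the commutator $[D_\ell,D_{\ell'}]$ is a scalar on the finite-dimensional invariant space $Y\cap E^\beta$. Taking traces, we see that the operators $D_\ell$ commute on $Y$. Write $x=x^++x^-$ with $x^+\in\bar L$ and $x^-\in L$, and for $y\in Y$ define
\begin{equation}\label{eq: G}
G_y(x)=U_x\exp\big(-D_{x^-}+\tfrac12\Omega(x^+,x^-)\big)y,
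\end{equation}
where the exponential is taken on $Y$. By \eqref{eq: deriv}, $\partial_\ell G_y=0$ for all $\ell\in L$. These are the Cauchy--Riemann equations in the variable $x^+$. As $y$ runs over a basis of $Y$, the real and imaginary parts of $G_y(x)$ form a basis of $E_x$. So $F$ is of holomorphic type.

We turn to the decay of correlations. Suppose that $Y\cap E^\beta\neq0$, and let $y$ be a unit vector in this space that is an eigenvector of every $D_\ell$, $\ell\in L$. For $\ell\ne0$ the vector $\ell+\bar\ell$ is real and non-zero, so \eqref{eq: ND} shows that $D_{\bar\ell}y\notin E_\C$. Hence $\|D_{\bar\ell}y\|>|\langle D_{\bar\ell}y,y\rangle|=\|D_\ell y\|$, and
\begin{equation}\label{eq: positive}
i\beta(\bar\ell,\ell)=\langle[D_{\bar\ell},D_\ell]y,y\rangle=\|D_{\bar\ell}y\|^2-\|D_\ell y\|^2>0.
\end{equation}
In particular $\beta(\ell+\bar\ell,\ell)\ne0$, so $\beta$ is non-degenerate. The weights of $\bar Y$ are the negatives of those of $Y$. Thus all weights are non-degenerate, and $Y$ and $\bar Y$ have no weight in common.

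By \eqref{eq: Weyl}, $D_vU_x=U_x(D_v+\Omega(v,x))$. For $h,h'\in\cM^\beta$ this gives
\[
i\beta(v,x)\langle U_xh,h'\rangle=-\langle U_xh,D_vh'\rangle-\langle U_xD_vh,h'\rangle.
\]
Iterating, we find that $\langle U_xh,h'\rangle$ decays faster than any power. For vectors of different weights it vanishes. So the norm $\delta(x)$ of the cross-covariance of $j_0$ and $j_x$ decays faster than any power, and so does $\p\le\delta$.

Finally we compute the variance. If $\delta(y-x)\le\frac12$, then the joint density of $(j_x,j_y)$ at $(\mathbf j,\mathbf j')$ differs from the product of the marginal densities by at most
\begin{equation}\label{eq: decouple}
C\delta(y-x)\,e^{-(|\mathbf j|^2+|\mathbf j'|^2)/4}.
\end{equation}
Hence $\kappa=\rho_2-\rho^2$ is integrable and decays faster than any power. We have
\begin{equation}\label{eq: cov}
\cov[N(W),N(W')]=\rho|W\cap W'|+\int_W\int_{W'}\kappa(y-x)\,dy\,dx.
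\end{equation}
Almost surely there is no zero on $\partial B_R$. Since all zeroes have the same orientation, $N(B_R)$ is, up to a fixed sign, the degree of $F/|F|$ on $\partial B_R$. Kronecker's integral and \eqref{eq: deriv} give
\[
N(B_R)=\int_{\partial B_R}\chi_y(j_y)\,dS(y),\qquad|\chi_y(u,M)|\le CR^{d-1}|u|^{1-d}(|u|+|M|)^{d-1}.
\]
The singularity at $u=0$ is integrable. So \eqref{eq: KR} and \eqref{eq: decouple} yield
\[
|\cov[N(B_1),N(B_R)]|\le CR^{2d-2}\sup_{|x|\ge R-1}\delta(x)\to0.
\]
Comparing with \eqref{eq: cov}, we obtain $\rho+\int\kappa=0$. Using \eqref{eq: cov} again,
\[
R^{1-d}\var[N(B_R)]=-R^{1-d}\int\kappa(x)\,|B_R\setminus(B_R+x)|\,dx\to-c_d\int|x|\,\kappa(x)\,dx,
\]
where $c_d>0$. To see that the limit is positive, consider the structure factor
\[
\rho+\int\cos(\xi\cdot x)\kappa(x)\,dx=-\int(1-\cos(\xi\cdot x))\kappa(x)\,dx.
\]
It is non-negative, and it tends to $\rho>0$ as $|\xi|\to\infty$. Its integral against $|\xi|^{-d-1}d\xi$ is a positive multiple of $-\int|x|\kappa(x)\,dx$.\qed

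\subsection{Proof of Corollary~\ref{cor: main}}
By Theorem~\ref{thm: main}, $F$ is of holomorphic type, so $d$ is even. Let $d=2$, so that $Y=\C y$. The field $G_y$ of \eqref{eq: G} is circular, because $y$ and $\bar y$ have different weights. In a linear complex coordinate $z$, \eqref{eq: positive} gives $\E|G_y(z)|^2=\|y\|^2|e^{\lambda z}|^2e^{c|z|^2}$ with $\lambda\in\C$ and $c>0$. The covariance of a holomorphic field is determined by its diagonal. Therefore $e^{-\lambda z}G_y(z)/\|y\|$ is a dilate of the GEF.

Suppose that $F$ is isotropic. For each $O\in SO(d)$ we have $VO=gV$ for some invertible $g$. So the set of $\xi$ that occur in rank-one matrices $\zeta\xi^T\in V_\C$ is invariant under rotations. By Proposition~\ref{prop: CR} it is non-empty and lies in the union of the annihilators of $L$ and $\bar L$, which meet only at $0$. An orbit is connected, so it spans an invariant subspace of one of them. For $d\ge3$ this is impossible, since $SO(d)$ acts irreducibly on $\C^d$. For $d=2$ it shows that the complex structure commutes with rotations, so the change of variable is a similarity. Up to equivalence, the GEF is invariant under rotations and reflections.\qed

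\section{Proof of Proposition~\ref{prop: CR}}\label{sec: algebra}

Assume that $\det$ does not change sign on $V$. By Lemma~\ref{lem: Pf}, $d=2n$ and $\beta_1\wedge\dots\wedge\beta_n\ne0$. Hence
\begin{equation}\label{eq: weights}
\text{no weight is zero, and no non-zero vector lies in the kernel of every weight.}
\end{equation}
On a finite-dimensional space a commutator cannot be a non-zero scalar, so every $\cM^\beta$ is infinite-dimensional. By \eqref{eq: char} and Lemma~\ref{lem: char}, $V_\C$ contains a matrix $\zeta\xi^T$ of rank one. We fix one such matrix. By \eqref{eq: inv} we may assume that $\zeta$ lies in a single weight space.

\subsection{Matrices of rank one}
\begin{lem}\label{lem: rank one}
For every invertible $M\in V$ we have $\xi^TM^{-1}\bar\zeta=0$. Moreover $V$ contains a matrix of corank two.
\end{lem}

\begin{proof}
Put $a=\xi^TM^{-1}\zeta$ and $b=\xi^TM^{-1}\bar\zeta$. For $z\in\C$, the matrix $M_z=M+z\zeta\xi^T+\bar z\bar\zeta\bar\xi^T$ lies in $V$, and
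\[
0\le\frac{\det M_z}{\det M}=|1+za|^2-|z|^2|b|^2.
\]
Taking $z=-1/a$, or $z$ large if $a=0$, gives $b=0$.

Suppose that $a$ also vanishes for all $M$. Taking real and imaginary parts, we find non-zero real vectors with $\xi_0^TM^{-1}\zeta_0=0$ for all invertible $M\in V$. Differentiating in $M$ gives $\xi_0^TM^{-1}VM^{-1}\zeta_0=0$, contrary to transitivity. So $a\ne0$ for some $M$. Then $M_{-1/a}$ is singular and has corank at most two. Corank one is excluded by Lemma~\ref{lem: trans}.
\end{proof}

By transitivity,
\[
\cI=\{(M,v)\in V\times(\R^d\setminus\{0\}):Mv=0\}
\]
is a vector bundle over $\R^d\setminus\{0\}$, and so a connected real-analytic manifold. Call $(M,v)\in\cI$ \emph{generic} if $\xi\cdot v\ne0$, $M$ has corank two and $\zeta\notin M\C^d$. The last two conditions together say that the augmented matrix $(M\,|\,\zeta)$ has rank at least $d-1$. They hold somewhere: perturb a matrix of corank two so that it has a left null vector $\eta$ with $\eta\cdot\zeta\ne0$. Thus the generic points are the complement of a proper analytic subset, and are dense.

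Let $(M,v)$ be generic. Let $K\subset\C^d$ be the kernel of $M$, and let $\pi$ be the projection onto $\C^d/M\C^d$. Let $w$ span the line in $K$ annihilated by $\xi$. The maps $C_M=\pi C|_K$, for $C\in V$, form a transitive space of real $2\times2$ matrices.

\begin{lem}\label{lem: kernel}
The vectors $w,\bar w$ are a basis of $K$, and $\pi\bar\zeta,\pi\zeta$ are a basis of $\C^d/M\C^d$. In these bases the maps $C_M$ are exactly the matrices $\operatorname{diag}(\lambda,\bar\lambda)$ with $\lambda\in\C$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: trans}, $C_M$ is invertible for a dense set of $C$. For such $C$ we have $t(M+tC)^{-1}\to C_M^{-1}\pi$ as $t\to0$. Lemma~\ref{lem: rank one} then shows that $C_M^{-1}\pi\bar\zeta$ is a non-zero multiple of $w$. Hence $C_Mw\in\C\pi\bar\zeta$ for all $C$. By transitivity, $w$ is not a multiple of a real vector, so $w,\bar w$ is a basis. Applying an invertible $C_M$ gives the second basis. All $\lambda$ occur, because a transitive space has dimension at least two.
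\end{proof}

Let $L\subset\C^d$ be the span of the vectors $w$, as $(M,v)$ runs over the generic points. Let $\Xi$ be the annihilator of $L$, so that $\xi\in\Xi$.

\begin{lem}\label{lem: Xi}
We have $L+\bar L=\C^d$. If $\zeta'\xi'^T\in V_\C$ has rank one, then $\xi'\in\Xi\cup\bar\Xi$.
\end{lem}

\begin{proof}
The space $L+\bar L$ contains $v$ for every generic $(M,v)$, which gives the first statement.

By Lemma~\ref{lem: kernel}, $\C w$ and $\C\bar w$ are the only lines in $K$ that all of the maps $C_M$ send into a single line. Lemmas~\ref{lem: rank one} and~\ref{lem: kernel} apply equally to $(\zeta',\xi')$. So, at points generic for both pairs, $\xi'\cdot w=0$ or $\bar\xi'\cdot w=0$. The first alternative says that $M$, with the rows $\xi^T$ and $\xi'^T$ appended, has rank less than $d$. This rank condition defines a closed analytic subset of $\cI$, and the second alternative defines another. The two subsets cover a dense set, and hence all of $\cI$. Therefore one of them equals $\cI$.
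\end{proof}

\subsection{A complex structure on the source}
We need the following result \cite[Theorem II]{Gab}.

\begin{gabber}
Let $\mathcal A$ be an algebra over $\C[\ep]/(\ep^2)$ and let $\mathcal N$ be a finitely generated $\mathcal A$-module, both flat over $\C[\ep]/(\ep^2)$. Suppose that $\mathcal A/\ep\mathcal A$ is commutative and Noetherian, and define a Poisson bracket on it by $[a,b]=\ep\{a,b\}$. Then the radical of the annihilator of $\mathcal N/\ep\mathcal N$ is closed under this bracket.
\end{gabber}

\begin{lem}\label{lem: direct}
We have $L\cap\bar L=0$.
\end{lem}

\begin{proof}
Fix a weight $\beta$. Consider the algebra generated by $\C^d$ and a central element $\ep$, with the relations $vv'-v'v=i\ep\beta(v,v')$. It acts on the external direct sum $\bigoplus_k\cM_k^\beta$, where $v$ acts as $D_v:\cM^\beta_k\to\cM^\beta_{k+1}$ and $\ep$ acts as the inclusion $\cM^\beta_k\to\cM^\beta_{k+2}$. This module is generated by its first two summands. Multiplication by $\ep$ is injective on the module, and on the algebra by the Poincar\'e--Birkhoff--Witt theorem. So Gabber's theorem applies to their quotients by $\ep^2$.

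The quotient of the module by $\ep$ is $\bigoplus_k\cM_k^\beta/\cM^\beta_{k-2}$. This is an extension of $\gr\cM^\beta$ by itself, so its support is $\Char^\beta$. We conclude that the polynomials vanishing on $\Char^\beta$ are closed under the bracket determined by $\{v,v'\}=i\beta(v,v')$. Here a vector is regarded as a linear function on covectors.

Let $u\in L\cap\bar L$ be real, and let $\ell,\ell'\in L$. By Lemmas~\ref{lem: char} and~\ref{lem: Xi}, $\Char^\beta\subset\Xi\cup\bar\Xi$. So the polynomials $u$ and $\ell\bar\ell'$ vanish on $\Char^\beta$, and hence so does
\[
\beta(u,\ell)\,\bar\ell'+\beta(u,\bar\ell')\,\ell.
\]
Evaluate this at a non-zero point of $\Char^\beta$. That point annihilates exactly one of $L$ and $\bar L$, and it follows that $\beta(u,\cdot)$ vanishes on that one. Since $u$ and $\beta$ are real, $\beta(u,\cdot)$ vanishes on $L+\bar L=\C^d$. This holds for every weight, so $u=0$ by \eqref{eq: weights}.
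\end{proof}

Let $J$ be the complex structure on $\R^d$ that equals $-i$ on $L$ and $i$ on $\bar L$. Then $L=\{v+iJv:v\in\R^d\}$ and $\xi^TJ=i\xi^T$.

\subsection{A complex structure on the target}
\begin{lem}\label{lem: I}
There is a complex structure $I$ on $\R^d$, commuting with $\Omega$, such that $CJ=IC$ for all $C\in V$.
\end{lem}

\begin{proof}
At a generic point, the kernel of $M$ is spanned by $w\in L$ and $\bar w$, so it is $J$-invariant. By continuity, $MJv=0$ for all $(M,v)\in\cI$. By transitivity, for each $v\ne0$ there is then a unique real matrix $I_v$, continuous in $v$, with
\[
CJv=I_vCv\quad\text{for all }C\in V_\C.
\]
Taking $C=\zeta\xi^T$ gives $I_v\zeta=i\zeta$, first when $\xi\cdot v\ne0$ and then for all $v$.

Let $(M,v)$ be generic and let $v'\in\R^d$. Choose a smooth curve $(M_t,v+tv')$ in $\cI$ with $M_0=M$. Differentiating $M_t(v+tv')=0$ and $M_tJ(v+tv')=0$ at $t=0$ gives $MJv'=I_vMv'$. So $I_v^2=-1$ on the image of $M$, and also on $\zeta$ and $\bar\zeta$. These span $\C^d$ by Lemma~\ref{lem: kernel}. By continuity, every $I_v$ is a complex structure.

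It remains to show that $I_v$ is constant. For $u=v-iJv\in\bar L$, the space $\cB_u=V_\C u$ is the $i$-eigenspace of $I_v$. It has dimension $n$, contains $\zeta$, and is complementary to its conjugate. By \eqref{eq: inv} it is the sum of the spaces $\cB^\beta_u=\cB_u\cap E^\beta$. Their dimensions are semicontinuous with constant sum, and so are constant. Hence each $\cB^\beta$ is a holomorphic subbundle of the trivial bundle $E^\beta$ over $\mathbb P(\bar L)=\C\mathbb P^{n-1}$.

We use a standard fact (compare Tango \cite{Ta}): \emph{over $\C\mathbb P^{n-1}$, a holomorphic subbundle of a trivial bundle of rank at most $n-1$ is constant.} Indeed, the total Chern classes of the subbundle and of the quotient have product $1$ in $\Z[t]/(t^n)$. Their degrees add up to at most $n-1$, so the product is $1$ in $\Z[t]$ and both classes are trivial. The Pl\"ucker map then has degree zero, and is constant.

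By \eqref{eq: weights}, $E^\beta$ and $E^{-\beta}$ are distinct, so each has dimension at most $n$. The fact applies to every weight space unless $E_\C=E^\beta\oplus E^{-\beta}$. In that case say $\zeta\in E^\beta$. Applying the fact to $\cB^\beta/\C\zeta\subset E^\beta/\C\zeta$ shows that $\cB^\beta$ is constant. Then $\cB_u^{-\beta}$ is a complement of the fixed subspace $\overline{\cB^\beta}$ in $E^{-\beta}$. Such complements form an affine space, so $\cB^{-\beta}$ is constant too. Thus $I=I_v$ is constant. It commutes with $\Omega$ because its eigenspaces are invariant.
\end{proof}

\subsection{Conclusion}
Let $Y=\{y\in E_\C:y^TI=iy^T\}$. Then $E_\C=Y\oplus\bar Y$, and $Y$ is invariant under the skew-symmetric matrices $\Omega(a,b)$. Write $T_\ell y=(1-P)D_\ell y=y^TA(0)\ell$. For $\ell=v+iJv\in L$ and $y\in Y$, Lemma~\ref{lem: I} gives
\[
T_\ell y=y^T(1+iI)A(0)v=0.
\]
So $D_\ell Y\subset E_\C$. Let $S_\ell y$ be the component of $D_\ell y$ in $\bar Y$. We must show that it vanishes.

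By conjugation, $T_{\bar\ell}$ vanishes on $\bar Y$. So $T_\ell=T_{\ell+\bar\ell}$ on $\bar Y$, and by \eqref{eq: ND} this map is injective when $\ell\ne0$. For $\ell,\ell'\in L$ and $y\in Y$, applying $1-P$ to $[D_\ell,D_{\ell'}]y\in E_\C$ gives
\[
T_\ell S_{\ell'}y=T_{\ell'}S_\ell y.
\]
Hence, if $S_\ell y=0$ for one $\ell\ne0$, then $S_{\ell'}y=0$ for all $\ell'$. As $\dim L=\dim\bar Y$, for each $y$ the map $\ell\mapsto S_\ell y$ is either zero or onto $\bar Y$.

Suppose that it is onto for some $y\in Y\cap E^\beta$. Since $S_\ell$ commutes with $\Omega$, we get $\bar Y\subset E^\beta$, and so $Y\subset E^{-\beta}$. Then $y$ has both of the weights $\beta$ and $-\beta$, so $\beta=0$, contrary to \eqref{eq: weights}. Therefore $S_\ell=0$ and $D_\ell Y\subset Y$. Together with Lemmas~\ref{lem: Xi} and~\ref{lem: direct}, this proves Proposition~\ref{prop: CR}.\qed

\end{document}
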